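\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\aC}{\mathsf{C}}
\newcommand{\aM}{\mathsf{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fw}{\mathfrak{w}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
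\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Fit}{Fit}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\RE}{Re}
\renewcommand{\phi}{\varphi}
\renewcommand{\theta}{\vartheta}

\begin{document}

\title[Pro-isomorphic zeta functions beyond nilpotent groups]
{Pro-isomorphic zeta functions of groups of polynomial subgroup growth
and of torsion-free pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pro-isomorphic zeta function of a finitely generated group counts the
finite-index subgroups that have the same profinite completion as the group
itself. We extend its theory from nilpotent groups to all finitely generated
groups of polynomial subgroup growth. For these, the zeta function is a finite
sum of Euler products whose local factors, at almost all primes, come from a
single linear algebraic group. Unless the zeta function is constant, its
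abscissa of convergence is rational and it continues meromorphically beyond the
abscissa. For virtually polycyclic groups we deduce an asymptotic formula, and
we determine the order of growth of the number of subgroups that are
isomorphic to the ambient group.

Locally, no restriction on the subgroup growth is needed: we prove that the
pro-isomorphic zeta function of every finitely generated torsion-free pro-$p$
group is a rational function in $p^{-s}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a finitely generated group. A subgroup of finite index is
\emph{pro-isomorphic} if its profinite completion is isomorphic to
$\widehat\Gamma$. Writing $a_n^\wedge(\Gamma)$ for the number of such
subgroups of index $n$, one forms the \emph{pro-isomorphic zeta function}
\[
\zeta^\wedge_\Gamma(s)=\sum_{n=1}^\infty a_n^\wedge(\Gamma)\,n^{-s}.
\]
For a finitely generated profinite group $G$, the series $\zeta_G^\wedge(s)$
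counts the open subgroups isomorphic to $G$, so that
$\zeta^\wedge_\Gamma=\zeta^\wedge_{\widehat\Gamma}$.

Grunewald, Segal and Smith~\cite{GSS} introduced these functions for
torsion-free nilpotent groups. They obtained an Euler product and showed that
its factors are rational functions, given by $p$-adic integrals over an
algebraic automorphism group. Subsequent work has stayed within the nilpotent
setting. The integrals were analysed under additional hypotheses
in~\cite{dSL,Be}. Berman, Klopsch and Onn~\cite{BKO} evaluated them for a
two-parameter family of class-$2$ groups, finding rational abscissae of
convergence and meromorphic continuations. Berman, Glazer and
Schein~\cite[Section~1.5]{BGS} note that the abscissa is rational for every
nilpotent group, by the methods of~\cite{HMR}, and ask whether one can always
continue beyond it.

For the zeta function counting \emph{all} finite-index subgroups, such an
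analytic theory is due to du Sautoy and Grunewald~\cite{dSG} for nilpotent
groups and to Sulca~\cite{Su} for virtually nilpotent groups. That series
converges somewhere precisely for the groups of polynomial subgroup growth, a
much larger class. Its finitely generated residually finite members are the
virtually soluble groups of finite rank~\cite{LMS}. The subgroup zeta function
of a finitely generated pro-$p$ group is rational if the group is $p$-adic
analytic~\cite{dS}, and otherwise it converges nowhere;
see~\cite[Chapter~4]{LS}.

We show that the pro-isomorphic zeta function is well behaved for all groups
of polynomial subgroup growth and, locally, far beyond them.

\subsection{Main results}

Call a power series in $p^{-s}$ \emph{$p$-rational} if it is the quotient of a
polynomial in $p^{-s}$ over $\Q$ by a finite product of factors $1-p^{a-bs}$,
with integers $a$ and $b\geq1$.

\begin{theorem}\label{thm:psg}
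Let $\Gamma$ be a finitely generated group of polynomial subgroup growth. There
are a finite set of primes $S$, a connected linear algebraic group $\aC$ over
$\Q$ and $p$-rational series $W_{j,p}(s)$ such that
\begin{equation}\label{equ:main}
\zeta^\wedge_\Gamma(s)=\Big(\sum_{j=1}^h\prod_{p\in S}W_{j,p}(s)\Big)
\cdot\prod_{p\notin S}\cZ_{\aC,p}(s),
\end{equation}
where $\cZ_{\aC,p}(s)$ is the integral \eqref{equ:ZC} over $\aC(\Q_p)$.

If $\Gamma$ has a proper pro-isomorphic subgroup, then the abscissa of
convergence $\alpha$ of $\zeta^\wedge_\Gamma(s)$ is a rational number, and
$\zeta^\wedge_\Gamma(s)$ continues meromorphically to $\RE(s)>\alpha-\delta$
for some $\delta>0$.
\end{theorem}

For nilpotent groups the last assertion answers the question in~\cite{BGS}. The
sum in \eqref{equ:main} cannot be avoided: already for polycyclic groups,
$a_n^\wedge(\Gamma)$ need not be multiplicative in $n$; see
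Example~\ref{exa:not-euler}.

The number $a_n^{\mathrm{iso}}(\Gamma)$ of subgroups of index $n$ that are
isomorphic to $\Gamma$ was also considered in~\cite{GSS}. It is not determined
by local conditions. If $\Gamma$ is the fundamental group of a closed
aspherical manifold, it counts the pointed $n$-sheeted coverings that are
homotopy equivalent to the manifold itself.

\begin{theorem}\label{thm:polycyclic}
Let $\Gamma$ be a virtually polycyclic group with a proper pro-isomorphic
subgroup. There are $\alpha\in\Q_{>0}$, an integer $\beta\geq1$ and a real
number $c>0$ such that, as $x\to\infty$,
\[
\sum_{n\leq x}a_n^\wedge(\Gamma)\sim c\,x^\alpha(\log x)^{\beta-1}
\qquad\text{and}\qquad
\sum_{n\leq x}a_n^{\mathrm{iso}}(\Gamma)\asymp x^\alpha(\log x)^{\beta-1}.
\]
\end{theorem}

Our local result makes no assumption on rank, subgroup growth or
presentations.

\begin{theorem}\label{thm:pro-p}
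Let $G$ be a finitely generated virtually pro-$p$ group that has no infinite
closed normal subgroup of finite exponent. Then $\zeta^\wedge_G(s)$ is
$p$-rational. In particular, this holds for every finitely generated
torsion-free pro-$p$ group and every compact $p$-adic analytic group.
\end{theorem}

\begin{remark}
The direct product of $\Z_p^n$ and a free pro-$p$ group of rank $d\geq2$ is a
basic example. It has exponential subgroup growth. Its open subgroups
isomorphic to itself are the open supplements to $\Z_p^n$, and its
pro-isomorphic zeta function is $\prod_{i=0}^{n-1}(1-p^{d+i-s})^{-1}$.

Without the hypothesis on normal subgroups, the r\^ole of $\Z_p^n$ can be taken
by groups such as $\F_p[[t]]$, and one meets integrals over local fields of
characteristic $p$. We make no claim in that case.
\end{remark}

\subsection{Methods}

We work with the monoid of open self-embeddings of a profinite group. Each
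single embedding splits the group into a contracted normal subgroup and a
stable complement. This is due to Reid~\cite{Re}, and the contracted part is
described by the work of Gl\"ockner and Willis~\cite{GW}; see
Section~\ref{sec:emb}. The difficulty is to control all embeddings at once.

For a pro-$p$ group we use a minimal idempotent in the closure of the monoid to
find one analytic quotient in which all the relevant subgroups can be seen.
Whether an embedding of this quotient lifts depends on the whole group, which
is essentially arbitrary. The main step, in Section~\ref{sec:pro-p}, shows that
the lifting condition is nevertheless subanalytic, because it is governed by
finitely many orbits of a compact group. Rationality then follows from the
theorem of Denef and van den Dries~\cite{DvdD}, which du Sautoy~\cite{dS} first
applied to groups. To set up the integral, in Section~\ref{sec:integrals}, we
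count subgroups by their generating tuples, an idea of Mann~\cite{Ma}.

For a soluble group the primes are linked through the action of the embeddings
on the quotient by the Fitting subgroup. In Section~\ref{sec:psg} we show by
Kummer theory that only finitely many outer automorphisms of this quotient
occur. Rigidity of eigenvalues of this kind also underlies the finiteness
theorem of Grunewald, Pickel and Segal~\cite{GPS}. The analysis of the Euler
product in Section~\ref{sec:analytic} uses resolution of singularities in the
manner of~\cite{De,dSG,CLT}. Section~\ref{sec:iso} treats isomorphic
subgroups.

Maps act on the left, and homomorphisms between profinite groups are
continuous.

\section{Open self-embeddings of profinite groups}\label{sec:emb}

Let $G$ be a finitely generated profinite group. The intersection of its open
subgroups of index at most $n$ is open and fully invariant. These subgroups
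form a base at the identity, so $\End(G)$ is a compact metrisable monoid under
uniform convergence. Let $\Emb(G)$ be the submonoid of injective endomorphisms
with open image. Thus $\zeta_G^\wedge(s)$ counts the subgroups $\psi(G)$ with
$\psi\in\Emb(G)$.

For $\phi\in\End(G)$ the powers $\phi^{n!}$ converge to an idempotent
$\phi^\omega$. We put
\[
N_\phi=\ker\phi^\omega,\qquad Q_\phi=\phi^\omega(G),
\]
and we write $\Fit(G)$ for the largest closed normal pronilpotent subgroup of
$G$. Comparing orders in finite characteristic quotients gives the following
fact.
\begin{equation}\label{equ:onto}
\text{If $\gamma\in\Aut(G)$ and $\gamma(B)\leq B$ for a closed subgroup $B$,
then $\gamma(B)=B$.}
\end{equation}

\begin{lemma}[cf.\ \cite{Re}]\label{lem:contraction}
Suppose that $G$ has no infinite closed normal subgroup of finite exponent, and
let $\phi\in\Emb(G)$.
\begin{enumerate}
\item We have $G=N_\phi\rtimes Q_\phi$ and $Q_\phi=\bigcap_n\phi^n(G)$, and
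$\phi$ restricts to an automorphism of $Q_\phi$.
\item The group $N_\phi$ is torsion-free, nilpotent and of finite rank.
\item We have $\phi^{-1}(\Fit(G))=\Fit(G)$, and $\phi$ induces an automorphism
of $G/\Fit(G)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $\phi$ commutes with the idempotent $\phi^\omega$, so it preserves both
$N_\phi$ and $Q_\phi$. Its powers $\phi^{n!}$ tend to the identity on $Q_\phi$.
On $N_\phi$ they tend to the trivial map, and then so do all powers $\phi^n$.
This gives (1).

The direct limit $L$ of $N_\phi\xrightarrow{\phi}N_\phi\xrightarrow{\phi}\cdots$
is a totally disconnected locally compact group. It contains $N_\phi$ as an
open subgroup, and $\phi$ induces a contractive automorphism of $L$. By
\cite[Theorems~A and~B]{GW}, such a group is the direct product of a closed
subgroup of finite exponent and finitely many torsion-free nilpotent $p$-adic
Lie groups. So the torsion elements of $N_\phi$ form a closed normal subgroup
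of $G$ of finite exponent. This subgroup is finite by hypothesis, and it is
trivial because $\phi$ is injective and contracts it. This gives (2).

Hence $N_\phi\leq\Fit(G)$. The closed normal subgroup $\phi^{-1}(\Fit(G))$ is
pronilpotent, so it lies between $N_\phi$ and $\Fit(G)$. Now (3) follows by
applying \eqref{equ:onto} to the inverse of the automorphism that $\phi$
induces on $G/N_\phi$.
\end{proof}

\section{Counting images of endomorphisms via $p$-adic integrals}
\label{sec:integrals}

Let $X$ be a compact $p$-adic analytic group, that is, a virtually pro-$p$ group
of finite rank; see~\cite{DDMS}. The group $X$ has a largest finite normal
subgroup. Moreover $\Aut(X)$ is again compact $p$-adic analytic
\cite[Theorem~5.7]{DDMS}.

We use the following facts about subanalytic subsets of compact $p$-adic
analytic manifolds; see \cite{DvdD} and \cite[Section~1]{dS}.
\begin{enumerate}
\item[(S1)] They are closed under Boolean operations, products and projections.
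They include zero sets and graphs of analytic maps, and they admit subanalytic
choice functions.
\item[(S2)] Each is a finite union of locally closed subsets, in fact of
submanifolds.
\item[(S3)] If $\mathcal T\subseteq\Z_p^n$ and
$f\colon\mathcal T\to\Z_p\smallsetminus\{0\}$ are subanalytic, then
$\int_{\mathcal T}|f(x)|_p^s\,dx$ is $p$-rational.
\end{enumerate}

Fix $d$ topological generators of $X$ and identify $\End(X)$ with a closed
subset of $X^d$. Write $d\theta$ for the endomorphism of the Lie algebra of $X$
induced by $\theta\in\End(X)$.

\begin{lemma}\label{lem:definable}
The sets $\End(X)$ and $\Emb(X)$ are subanalytic, and so is every closed
subgroup of $\Aut(X)$. The evaluation map $\End(X)\times X\to X$, composition
and the function $\theta\mapsto\det d\theta$ are subanalytic. For
$\theta\in\Emb(X)$ we have $|X:\theta(X)|=|\det d\theta|_p^{-1}$.
\end{lemma}

\begin{proof}
Let $U$ be a uniform open normal subgroup of $X$, of index $m$. The $m$th powers
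in $U$ form a uniform open normal subgroup $W$, and every endomorphism of $X$
maps $W$ into $U$. Fix a transversal to $W$ in $X$ that contains $1$. Then each
$\theta\in\End(X)$ has the form
\[
\theta(t\exp w)=y_t\exp(aw),\qquad a\in\Hom_{\Z_p}(\log W,\log U),\quad y_t\in X,
\]
with $t$ in the transversal. Conversely, $(a,(y_t))$ defines an endomorphism if
and only if $a$ is a Lie homomorphism, $\Ad(y_t)a=a\Ad(t)$ for all $t$, and
$y_ty_{t'}=y_{t''}\exp(aw)$ whenever $tt'=t''\exp w$. These are finitely many
analytic equations on a compact manifold. Evaluation and $\det d\theta$ are
analytic in these coordinates, and composition is defined by evaluation.

We have $\theta\in\Emb(X)$ if and only if $\det d\theta\neq0$ and $\theta$ is
injective on the largest finite normal subgroup. In that case $\theta$
multiplies Haar measure by $|\det d\theta|_p$, which gives the index.

Finally, $X\rtimes\Aut(X)$ is analytic, so $\Aut(X)$ acts analytically on $X$. A
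closed subgroup of $\Aut(X)$ is therefore the image in $X^d$ of a compact
manifold under an analytic map.
\end{proof}

\begin{proposition}\label{pro:analytic}
Let $\cE\subseteq\Emb(X)$ be subanalytic and put
$\cH=\{\theta(X)\mid\theta\in\cE\}$. Then $\sum_{H\in\cH}|X:H|^{-s}$ is
$p$-rational.
\end{proposition}

\begin{proof}
The Frattini subgroup of $X$ is open. So the generating $d$-tuples form a
non-empty compact open set $\mathcal O\subseteq X^d$, whose normalised Haar
measure $\varrho$ is a positive rational number. Each $H\in\cH$ is isomorphic to
$X$, so the tuples generating $H$ have measure $\varrho\,|X:H|^{-d}$.

The tuples that generate some member of $\cH$ form the subanalytic set
$\mathcal T=\{\theta(y)\mid\theta\in\cE,\ y\in\mathcal O\}$. Choose $\theta$ as a
subanalytic function of $x=\theta(y)\in\mathcal T$, and put $f(x)=\det d\theta$.
Then $|f(x)|_p^{-1}$ is the index of the subgroup generated by $x$. Hence
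\[
\sum_{H\in\cH}|X:H|^{-s}=\varrho^{-1}\int_{\mathcal T}|f(x)|_p^{\,s-d}\,dx .
\]
In exponential coordinates on the cosets of a uniform subgroup, Haar measure is
a rational multiple of the additive measure. Thus (S3) applies.
\end{proof}

\section{Rationality for pro-$p$ groups}\label{sec:pro-p}

In this section $G$ is as in Theorem~\ref{thm:pro-p}, and $\cM$ denotes the
closure of $\Emb(G)$ in $\End(G)$.

\begin{lemma}\label{lem:idempotent}
There is $\phi\in\Emb(G)$ such that, for $e=\phi^\omega$ and $Q=e(G)$, the map
$e\psi$ restricts to an automorphism of $Q$ for every $\psi\in\cM$.
\end{lemma}

\begin{proof}
The Frattini subgroup $\Phi(G)$ is open, so it contains a fully invariant open
subgroup $I$. Choose $\phi\in\Emb(G)$ with $|\phi(G)I:I|$ minimal. Each element
of $\cM$ agrees modulo $I$ with an element of $\Emb(G)$, so this is also the
minimum over $\cM$. As $e(G)\leq\phi(G)$, the minimum is attained by $e$.

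For $\psi\in\cM$ the element $e\psi e\in\cM$ has its image in $Q$. Hence
$e\psi(Q)I=QI$. Applying $e$ gives $e\psi(Q)\,e(I)=Q$, and $e(I)\leq\Phi(Q)$.
So $e\psi(Q)=Q$. Finitely generated profinite groups are Hopfian, and the claim
follows.
\end{proof}

Fix such $\phi$, $e$ and $Q$, and put $N=\ker e$. By the lemma, $\psi(Q)$ is a
complement to $N$ in $G$ for every $\psi\in\Emb(G)$. Let $R$ be the largest
normal subgroup of $G$ that is contained in $\psi(G)$ for all
$\psi\in\Emb(G)$.

\begin{lemma}\label{lem:quotient}
The group $X=G/R$ is $p$-adic analytic. We have $R\leq Q$, and every
$\psi\in\cM$ restricts to an automorphism of $R$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:contraction}, $N$ is an open subgroup of its Mal'cev
completion $\exp\fn$, where $\fn$ is a finite-dimensional nilpotent Lie algebra
over $\Q_p$. The closed complements to $N$ are the groups
$\{c(q)q\mid q\in Q\}$, with $c$ in the set $Z$ of continuous cocycles $Q\to N$.

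Let $q_1,\dots,q_r$ generate $Q$. In the nilpotent Lie algebra of all maps
$Z\to\fn$, consider the maps
\[
c\mapsto B\log c(q_i),\qquad B\in\End_{\Q_p}(\fn),\quad 1\leq i\leq r.
\]
They generate a finite-dimensional subalgebra $\fw$, which is invariant under
the pointwise action of $Q$. For $q\in Q$ let $\tilde c(q)$ be the map
$c\mapsto c(q)$. The cocycle identity shows that $\tilde c(q)\in\exp\fw$ when
$q$ is a word in the $q_i$. Since $\fw$ is closed under pointwise limits, this
holds for all $q\in Q$.

Thus $q\mapsto(\tilde c(q),\Ad(q)|_\fn)$ is a continuous homomorphism from $Q$
to the $p$-adic Lie group $\exp\fw\rtimes\Ad(Q)|_\fn$. Its kernel $Q_1$
centralises $N$, so it is normal in $G$, and it lies in every closed complement
to $N$. Therefore $Q_1\leq R$. As $N$ and $Q/Q_1$ have finite rank, $X$ is
analytic.

Let $\psi\in\Emb(G)$. For every $\psi'\in\Emb(G)$ we have $R\leq\psi\psi'(G)$, so
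the normal subgroup $\psi^{-1}(R)$ lies in $\psi'(G)$. Hence
$\psi^{-1}(R)\leq R$. Also $R\leq\bigcap_n\psi^n(G)=Q_\psi$, and
\eqref{equ:onto} applied to $Q_\psi$ gives $\psi(R)=R$. Taking $\psi=\phi$ we see
that $R\leq Q$. By compactness, $\psi(R)=R$ persists for $\psi\in\cM$. Finally
$\psi|_R=e\psi|_R$ is injective by Lemma~\ref{lem:idempotent}.
\end{proof}

Write $\bar\psi\in\End(X)$ for the map induced by $\psi\in\cM$, and put
\[
\cE=\{\bar\psi\mid\psi\in\Emb(G)\},\qquad
\cA=\{\bar\gamma\mid\gamma\in\Aut(G)\},\qquad
\Sigma=\bar e\,\cE .
\]
Then $\cE\subseteq\Emb(X)$, and $\cA$ is a closed subgroup of $\Aut(X)$. The set
$\Sigma$ consists of epimorphisms $X\to Q/R$, and $\cA$ acts on it by
composition on the right. The series $\zeta_G^\wedge(s)$ counts the subgroups
$\theta(X)$ with $\theta\in\cE$, so our task is to show that $\cE$ is
subanalytic.

\begin{lemma}\label{lem:lifting}
Let $\theta\in\Emb(X)$ and $\psi\in\cM$ satisfy $\bar e\theta=\bar e\bar\psi$.
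Then $\theta\in\cE$. Consequently
\[
\cE=\{\theta\in\Emb(X)\mid\bar e\theta\in\Sigma\},\qquad
\Sigma=\{\bar e\bar\psi\mid\psi\in\cM\}\cap\bar e\Emb(X).
\]
\end{lemma}

\begin{proof}
Since $R\leq Q$, the map $g\mapsto(gR,e(g))$ identifies $G$ with the fibre
product of $X$ and $Q$ over $Q/R$. By hypothesis,
$g\mapsto(\theta(gR),e\psi(g))$ takes its values in this fibre product. It is
thus an endomorphism of $G$ that induces $\theta$ on $X$ and agrees with $\psi$
on $R$. By Lemma~\ref{lem:quotient} it belongs to $\Emb(G)$.
\end{proof}

\begin{lemma}\label{lem:restriction}
Let $\theta\in\cE$, and let $Y$ be a compact $p$-adic analytic group. Only
finitely many epimorphisms $X\to Y$ have a given restriction to $\theta(X)$.
\end{lemma}

\begin{proof}
Write $\theta=\bar\psi$ with $\psi\in\Emb(G)$, and let $P$ be the image of
$N_\psi$ in $X$. It is a finitely generated nilpotent normal subgroup with
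$X=P\theta(X)$. Suppose that epimorphisms $r,r'$ agree on $\theta(X)$. The
subgroup $r(P)r'(P)$ of $Y$ is closed, nilpotent and normal, so its torsion
elements lie in the largest finite normal subgroup $Y_0$ of $Y$.

Each $x\in P$ has a positive power in $\theta(X)$. Since roots are unique in
torsion-free nilpotent groups, $r'(x)\in r(x)Y_0$. So, given $r$, there are
finitely many possibilities for $r'$ on the generators of $P$.
\end{proof}

\begin{proposition}\label{pro:orbits}
The group $\cA$ has finitely many orbits on $\Sigma$.
\end{proposition}

\begin{proof}
\emph{Step 1: some orbit is open in $\Sigma$.} Two elements of $\Emb(G)$ with the
same image differ by an automorphism on the right. So $\Sigma$ is a countable
union of compact orbits. By Lemma~\ref{lem:lifting}, it is also the intersection
of a compact set and a subanalytic set. By (S2) it is therefore a finite union
of locally closed sets.

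One of these sets is dense in a non-empty open subset of $\Sigma$. Hence
$\Sigma$ has a non-empty open subset that is locally compact. By Baire's
theorem, some orbit $r_0\cA$ has non-empty interior in $\Sigma$, and so it is
open in $\Sigma$. Write $r_0=\bar e\bar\psi_0$ with $\psi_0\in\Emb(G)$, and choose
an open set $\mathcal W\subseteq\End(X)$ with $\mathcal W\cap\Sigma=r_0\cA$.

\emph{Step 2: finitely many embeddings move all of $\Sigma$ into this orbit.} Let
$\psi\in\cM$. By Lemma~\ref{lem:idempotent}, $(e\psi e)^\omega=e$. So
$b=\lim_n(e\psi e)^{n!-1}\in\cM$ satisfies $e\psi b=e$, and $e\psi b\psi_0$
induces $r_0$. Choose $\psi'\in\Emb(G)$ close to $b\psi_0$. Then
$\bar e\bar\eta\bar\psi'\in\mathcal W$ for all $\eta\in\cM$ in a neighbourhood of
$\psi$. By compactness of $\cM$ there are $\theta_1,\dots,\theta_m\in\cE$ such
that every $r\in\Sigma$ satisfies
\[
r\theta_i\in\mathcal W\cap\Sigma=r_0\cA\qquad\text{for some $i$.}
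\]

\emph{Step 3: for $\theta\in\cE$, the $r\in\Sigma$ with $r\theta\in r_0\cA$ lie in
finitely many orbits.} Write $\theta=\bar\psi$ with $\psi\in\Emb(G)$, and let
$\cA_\theta$ be the stabiliser of $\theta(X)$ in $\cA$, an open subgroup. A lift
to $\Aut(G)$ of $\gamma\in\cA_\theta$ stabilises $\psi(G)$. Hence
$\kappa(\gamma)=\theta^{-1}\gamma\theta$ lies in $\cA$.

The continuous homomorphism $\kappa\colon\cA_\theta\to\cA$ has finite kernel, by
Lemma~\ref{lem:restriction}. Both groups are compact $p$-adic analytic of the
same dimension, so the image has finite index. Write
$\cA=\bigcup_{j=1}^l\gamma_j\,\kappa(\cA_\theta)$.

If $r\theta=r_0\gamma_j\kappa(\gamma)$, then
$(r\gamma^{-1})\theta=r_0\gamma_j$. By Lemma~\ref{lem:restriction}, this leaves
finitely many possibilities for $r\gamma^{-1}$. Steps 2 and 3 together prove the
proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pro-p}]
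By Lemma~\ref{lem:definable} and Proposition~\ref{pro:orbits}, the set $\Sigma$
is subanalytic. By Lemma~\ref{lem:lifting}, so is $\cE$. Now apply
Proposition~\ref{pro:analytic}.
\end{proof}

\section{Groups of polynomial subgroup growth and their Euler products}
\label{sec:psg}

Let $\Gamma$ be as in Theorem~\ref{thm:psg}. We may assume that $\Gamma$ is
residually finite. By~\cite{LMS} it is then virtually soluble of finite rank. We
use the standard structure theory of such groups; see \cite[Chapter~5]{LS} and
\cite{LR}. The Fitting subgroup $F$ of $\Gamma$ is a nilpotent minimax group
with finite torsion subgroup $T$, and $\Pi=\Gamma/F$ is virtually abelian.

Put $G=\widehat\Gamma$. For every $m$ the subgroup $F^m$ has finite index in $F$,
and $\Gamma/F^m$ is virtually polycyclic. So the closure of $F$ in $G$ is
$\widehat F=\prod_pF_p$, where the pro-$p$ completions $F_p$ have finite rank.
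From now on $Q$ denotes $G/\widehat F=\widehat\Pi$.

Let $V$ be the rational Lie algebra of the Mal'cev completion of $F/T$. Choose a
finite set of primes $S$, containing the prime divisors of $|T|$ and the primes
up to the class of $F$, such that the $\Z[1/S]$-span $\fL$ of $\log(F/T)$ is a
Lie lattice and
\[
F_p=\exp(\fL\otimes\Z_p)\qquad\text{for $p\notin S$.}
\]
We shall enlarge $S$ finitely many times. Note that closed subgroups of $G$ of
finite exponent are finite, so that Lemma~\ref{lem:contraction} applies.

The following criterion will be used twice. Suppose that $F\leq B\leq\Gamma$,
that $B/F$ is nilpotent, and that $B$ acts unipotently on $V$ and nilpotently on
$T$. Then $B$ stabilises a finite series in $F$, and so $B$ is nilpotent. If $B$
is also normal in $\Gamma$, it follows that $B=F$.

Choose a free abelian normal subgroup $A_0$ of finite index in $\Pi$ that lies
in $\mathrm C_\Gamma(T)F/F$. As $F$ acts unipotently on $V$, the composition
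factors of $V\otimes\overline\Q$ under the preimage of $A_0$ are characters
$\chi_1,\dots,\chi_n$ of $A_0$. Their values are $S$-units in a number field $k$.
By the criterion, $\chi=(\chi_1,\dots,\chi_n)$ is injective.

Let $A=(\Pi^{m_0})^{m_1}\leq A_0$, where $m_0=|\Pi:A_0|$, and where $m_1\geq1$ is
chosen so that the values of the $\chi_i$ on $A$ generate a torsion-free group
$\Lambda\leq k^\times$. Then $\widehat A$ is open and characteristic in $Q$, and
$\chi$ extends to an embedding $\widehat A\to\widehat\Lambda^n$.

For each prime $\fl$ of $k$ above a prime $\ell\notin S$, reduction modulo $\fl$
extends continuously to $\widehat\Lambda$. Suppose that $g\in G$ has image
$a\in\widehat A$. By continuity, the eigenvalues of $g$ on $\fL/\ell\fL$ are the
reductions of $\chi_1(a),\dots,\chi_n(a)$ modulo $\fl$.

\begin{lemma}\label{lem:kummer}
Let $y_1,\dots,y_r\in\widehat\Lambda\smallsetminus\{1\}$. There are infinitely
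many primes $\fl$ modulo which all the $y_j$ are non-trivial.
\end{lemma}

\begin{proof}
For each $j$, the maps $h\in\Hom(\Lambda,\Z)$ whose continuous extension kills
$y_j$ form a subgroup of infinite index. So some $h$ satisfies $h(y_j)\neq0$ in
$\widehat\Z$ for all $j$.

Kummer theory embeds the Galois group of $k(\mu_m,\Lambda^{1/m})$ over $k(\mu_m)$
in $\Hom(\Lambda,\mu_m)$. The index of the image divides a constant $c$ that is
independent of $m$; see~\cite{PS}. Choose $m$ such that
$c\,h(y_j)\not\equiv0\pmod m$ for all $j$, and let $\xi$ generate $\mu_m$. The
character $\lambda\mapsto\xi^{ch(\lambda)}$ lies in the Galois group.

By Chebotarev's theorem, this character is the $m$th power residue symbol on
$\Lambda$ at infinitely many primes of $k(\mu_m)$ that are split over $k$. The
symbol factors through reduction, and it is non-trivial on each $y_j$.
\end{proof}

\begin{proposition}\label{pro:finite-out}
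We have $\Fit(G)=\widehat F$. Every $\psi\in\Emb(G)$ preserves $\widehat F$ and
induces an automorphism of $Q$. These automorphisms have finite image in
$\mathrm{Out}(Q)$.
\end{proposition}

\begin{proof}
Let $P$ be a closed normal pro-$p$ subgroup of $G$. It centralises $F_\ell$ for
$\ell\neq p$. If $g\in P$ has image $a\in\widehat A$, then $\chi(a)$ is therefore
trivial modulo almost all $\fl$, and $a=1$ by Lemma~\ref{lem:kummer}. So the
image of $P$ in $Q$ is a finite normal $p$-subgroup.

This image centralises $\widehat A$. The group $\mathrm C_\Pi(A)$ is
finite-by-(free abelian), so all torsion elements of its completion lie in
$\Pi$. Hence the image of $P$ is $B/F$ for a normal subgroup $B$ of $\Gamma$. As
$B$ lies in the pronilpotent group $P\widehat F$, it acts nilpotently on $T$. For
$\ell\notin S\cup\{p\}$ its elements act on $F_\ell$ by inner automorphisms, so
$B$ is unipotent on $V$. The criterion gives $B=F$, and thus
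$\Fit(G)=\widehat F$.

By Lemma~\ref{lem:contraction}, each $\psi\in\Emb(G)$ preserves $\widehat F$ and
induces some $\tau\in\Aut(Q)$. For $\ell\notin S$, the derivative of $\psi$ on
$F_\ell$ is invertible on $V\otimes\Q_\ell$. It conjugates the action of any
$g\in G$ into that of $\psi(g)$, so the two have the same characteristic
polynomial.

Let $a\in A$. It follows that, modulo each $\fl$, the tuple $\chi(\tau(a))$ is a
permutation of $\chi(a)$. Suppose that $\chi(\tau(a))$ differed in
$\widehat\Lambda^n$ from all $n!$ permutations of $\chi(a)$. Choosing a
non-trivial coordinate in each of the $n!$ quotients would contradict
Lemma~\ref{lem:kummer}. So $\chi(\tau(a))$ is a permutation of $\chi(a)$. In
particular $\tau(a)\in A$, and there are finitely many possibilities for
$\tau|_{\widehat A}$.

Two automorphisms of $Q$ that agree on $\widehat A$ and on $Q/\widehat A$ differ
by a cocycle. The group $H^1(Q/\widehat A,\widehat A)$ is finite, and
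coboundaries give inner automorphisms. This completes the proof.
\end{proof}

Put $G_p=G/\prod_{\ell\neq p}F_\ell$, an extension of $F_p$ by $Q$. Then $G$ is
the fibre product of all the $G_p$ over $Q$. Every open subgroup $H$ with
$H\widehat F=G$ is the fibre product of its images $H_p\leq G_p$, and
$|G:H|=\prod_p|G_p:H_p|$.

For $\tau\in\Aut(Q)$, let $\cH_\tau$ be the set of images of those
$\psi\in\Emb(G)$ that induce $\tau$. Let $\cH_{\tau,p}$ be the set of images of
those $\psi\in\Emb(G_p)$ that preserve $F_p$ and induce $\tau$. By the fibre
product description, an open supplement $H$ to $\widehat F$ lies in $\cH_\tau$
if and only if $H_p\in\cH_{\tau,p}$ for all $p$. Put
\[
\zeta_{\tau,p}(s)=\sum_{H\in\cH_{\tau,p}}|G_p:H|^{-s}.
\]

\begin{proposition}\label{pro:euler}
Each $\zeta_{\tau,p}(s)$ is $p$-rational. After enlarging $S$, there are
$\tau_1,\dots,\tau_h\in\Aut(Q)$ such that
\[
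\zeta_\Gamma^\wedge(s)=D(s)\prod_{p\notin S}\zeta_{1,p}(s),\qquad\text{where}\quad
D(s)=\sum_{j=1}^h\prod_{p\in S}\zeta_{\tau_j,p}(s).
\]
\end{proposition}

\begin{proof}
If $\cH_{\tau,p}$ is non-empty, it consists of all open supplements to $F_p$ in
$G_p$ of one isomorphism type as groups over $Q$. So any two such sets are equal
or disjoint. The same holds for the sets $\cH_\tau$, and $\cH_\tau$ depends only
on the outer class of $\tau$. By Proposition~\ref{pro:finite-out}, the open
subgroups isomorphic to $G$ thus form a finite disjoint union of non-empty sets
$\cH_{\tau_1},\dots,\cH_{\tau_h}$.

Pick one member of each set, and let $S$ contain the primes dividing their
indices. For $p\notin S$ we then have $G_p\in\cH_{\tau_j,p}$, whence
$\cH_{\tau_j,p}=\cH_{1,p}$. This proves the formula.

For rationality, fix $\tau$ and $p$. Let $B\leq G_p$ be the preimage of a
characteristic open abelian subgroup of $Q$ that acts trivially on
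$F_p/\Phi(F_p)$. Then $B/\Phi(F_p)$ is nilpotent, so $B$ is pronilpotent. Its
Hall $p'$-subgroup $R$ is normal in $G_p$, and $X=G_p/R$ is $p$-adic analytic.

The group $R$ maps isomorphically onto a characteristic subgroup $\bar R$ of $Q$.
Every embedding that preserves $F_p$ and induces $\tau$ maps $R$ onto itself.
Moreover $G_p$ is the fibre product of $X$ and $Q$ over $Q/\bar R$. So these
embeddings correspond precisely to the $\theta\in\Emb(X)$ that induce the same
automorphism of $Q/\bar R$ as $\tau$ does. This condition is subanalytic, and
Proposition~\ref{pro:analytic} applies.
\end{proof}

\begin{example}\label{exa:not-euler}
Let $\mathfrak o$ be the ring of integers of a cubic field, and let
$\varepsilon\equiv1\pmod6$ be a unit of infinite order. Then $6$ divides
$|\mathfrak o:\Z[\varepsilon]|$. As its degree is odd, $\varepsilon$ is not
conjugate to $\varepsilon^{-1}$. Let $\Gamma=M\rtimes\langle t\rangle$, where $t$
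acts on $M=\mathfrak o\oplus\Z[\varepsilon]$ as $(\varepsilon,\varepsilon^{-1})$.
By the proof of Proposition~\ref{pro:finite-out}, only $\tau=\pm1$ can occur.

Let $M'$ be $M$ with the action of $t$ inverted. It embeds in $M$ with finite
index, so $\cH_{-1}\neq\varnothing$. The kernel of the minimal polynomial of
$\varepsilon$, evaluated at $t$, is $\mathfrak o$ in $M$ and $\Z[\varepsilon]$ in
$M'$. Hence $M\otimes\Z_p\not\cong M'\otimes\Z_p$ for $p=2$ and for $p=3$.

So $\cH_{-1}$ is disjoint from $\cH_1$, and all its members have index divisible
by $6$. Thus $a_n^\wedge(\Gamma)$ agrees with the multiplicative counting
function of $\cH_1$ at all prime powers, but not at all $n$. It is therefore not
multiplicative.
\end{example}

\section{The algebraic group, abscissae of convergence and meromorphic
continuation}\label{sec:analytic}

Put $\Delta=\Gamma/T$ and fix generators $\gamma_1,\dots,\gamma_d$ of $\Delta$. For
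a commutative $\Q$-algebra $\Bbbk$ write $V_\Bbbk=V\otimes\Bbbk$, and form the
group
\[
\Delta_\Bbbk=(\exp V_\Bbbk\rtimes\Delta)\big/\{(f^{-1},f)\mid f\in F/T\},
\]
an extension of $\exp V_\Bbbk$ by $\Pi$. Let $\widetilde\aC(\Bbbk)$ be the group
of automorphisms $c$ of $\Delta_\Bbbk$ that induce the identity on $\Pi$ and act
on $\exp V_\Bbbk$ through a $\Bbbk$-linear Lie automorphism $u=u(c)$.

Writing $c(\gamma_i)=\exp(v_i)\gamma_i$, we identify $c$ with the point
$(u,v_1,\dots,v_d)$ of the affine space $\aM=\End(V)\times V^d$. A point of $\aM$
with $\det u\neq0$ arises in this way if and only if $u$ is a Lie automorphism
and the assignment respects both conjugation by the $\gamma_i$ and the relations
of a finite presentation of $\Pi$. These conditions are polynomial. So
$\widetilde\aC$ is a linear algebraic group over $\Q$, closed in the open subset
$\det u\neq0$ of $\aM$. Its left translations extend to polynomial maps of $\aM$.

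Let $\aC$ be the identity component of $\widetilde\aC$. The lattice $\fL$ gives
$\aM$ and these groups a structure over $\Z[1/S]$. For $p\notin S$ put
\begin{equation}\label{equ:ZC}
\cZ_{\aC,p}(s)=\int_{\aC(\Q_p)\cap\aM(\Z_p)}|\det u(c)|_p^s\,d\mu_p(c),
\end{equation}
where $\mu_p$ is the left Haar measure with $\mu_p(\aC(\Z_p))=1$.

\begin{lemma}\label{lem:integral}
After enlarging $S$, we have $\zeta_{1,p}(s)=\cZ_{\aC,p}(s)$ for all $p\notin S$.
\end{lemma}

\begin{proof}
The preimage $L_p$ of $\Pi$ in $G_p$ is the subgroup $F_p\Delta$ of
$\Delta_{\Q_p}$. An element of $\Emb(G_p)$ that preserves $F_p$ and induces the
identity on $Q$ maps $L_p$ into itself. It acts on $F_p$ through an injective
Lie endomorphism, so it defines a point of $\widetilde\aC(\Q_p)\cap\aM(\Z_p)$.

Conversely, such a point $c$ gives a homomorphism $\Gamma\to L_p\leq G_p$. Its
continuous extension to $G$ factors through an element of $\Emb(G_p)$ that
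preserves $F_p$ and induces the identity on $Q$. The image has index
$|\det u(c)|_p^{-1}$, and two points give the same image if and only if they lie
in the same coset $c\,\widetilde\aC(\Z_p)$.

For almost all $p$, the theorem of Lang and Hensel's lemma give
$\widetilde\aC(\Q_p)=\aC(\Q_p)\widetilde\aC(\Z_p)$; compare~\cite{dSL}. So the
cosets can be counted in $\aC(\Q_p)$.
\end{proof}

Let $\overline\aC$ be the closure of $\aC$ in $\aM$. Its boundary
$\overline\aC\smallsetminus\aC$ is the zero locus of $\det u$. By Hironaka's
theorem there is a proper morphism $Y\to\overline\aC$ over $\Q$, with $Y$ smooth,
that is an isomorphism over $\aC$ and for which $Y\smallsetminus\aC$ is a divisor
with simple normal crossings. Let $E_i$, $i\in J$, be the irreducible components
of this divisor over $\Q$. For a non-zero left-invariant top form $\omega$ on
$\aC$, write
\[
\operatorname{ord}_{E_i}(\det u)=b_i\geq1,\qquad
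\operatorname{ord}_{E_i}(\omega)=-a_i-1 .
\]
Put $\alpha_0=\max_ia_i/b_i$ and $\alpha_1=\max_i(a_i+1)/b_i$, both being
$-\infty$ if $J=\varnothing$. Let $\beta$ be the number of $i$ with
$(a_i+1)/b_i=\alpha_1$.

\begin{proposition}\label{pro:continuation}
After enlarging $S$, the product $\cZ(s)=\prod_{p\notin S}\cZ_{\aC,p}(s)$ is
equal to $1$ if $J=\varnothing$. Otherwise it has abscissa of convergence
$\alpha_1>0$ and continues meromorphically to $\RE(s)>\alpha_1-\delta$ for some
$\delta>0$. Its only pole on the line $\RE(s)=\alpha_1$ is at $s=\alpha_1$, and
this pole has order $\beta$.
\end{proposition}

\begin{proof}
Let $S$ contain all primes at which the above data have bad reduction. For
$I\subseteq J$, let $E_I^\circ$ be the locus of points that lie on $E_i$ exactly
for $i\in I$. Put $X_i=p^{a_i-b_is}$. By properness, the domain of integration
in \eqref{equ:ZC} is $Y(\Z_p)\cap\aC(\Q_p)$.

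On the residue disc of a point of $E_I^\circ(\F_p)$, the density
$|\det u|_p^s\,|\omega|_p$ equals $\prod_{i\in I}|y_i|_p^{b_is-a_i-1}\,dy$ in
suitable coordinates. Also $\aC(\Z_p)$ has $\omega$-volume
$|\aC(\F_p)|\,p^{-\dim\aC}$. As in~\cite{De} we obtain
\begin{equation}\label{equ:denef}
\cZ_{\aC,p}(s)=\sum_{I\subseteq J}\frac{|E_I^\circ(\F_p)|}{|\aC(\F_p)|}
\prod_{i\in I}\frac{(p-1)X_i}{1-X_i}.
\end{equation}
The term for $I=\varnothing$ is $1$. This settles the case $J=\varnothing$, and
we now assume $J\neq\varnothing$.

Let $k_i$ be the algebraic closure of $\Q$ in the function field of $E_i$, and
let $e_i(p)$ be the number of primes of $k_i$ of degree one above $p$. Put
$\delta=(4\max_ib_i)^{-1}$. For $\RE(s)>\alpha_1-\delta$ we have
$|X_i|\leq p^{-3/4}$. The Lang--Weil estimates then give, uniformly in this
half-plane,
\[
\cZ_{\aC,p}(s)=1+\sum_{i\in J}e_i(p)X_i+O(p^{-5/4}).
\]
Hence $\cZ(s)$ is the product of the Dedekind zeta functions
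$\zeta_{k_i}(b_is-a_i)$, $i\in J$, and an Euler product that converges absolutely
and is holomorphic for $\RE(s)>\alpha_1-\delta$. At $s=\alpha_1$ all factors of
the latter are positive, so its value is non-zero. This gives the continuation
and the statement about poles. The abscissa is $\alpha_1$ because the
coefficients of $\cZ(s)$ are non-negative.

Finally, for large primes that split completely in all $k_i$, formula
\eqref{equ:denef} is an infinite series with non-negative integer coefficients.
It converges for $\RE(s)>\alpha_0$. So $\alpha_0\geq0$, and hence $\alpha_1>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psg}]
Formula \eqref{equ:main} follows from Proposition~\ref{pro:euler} and
Lemma~\ref{lem:integral}. The function $D(s)$ is meromorphic on $\mathbb C$. All
series involved have non-negative coefficients. So the abscissa of
$\zeta_\Gamma^\wedge(s)$ is the largest of $\alpha_1$ and the abscissae of the
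$p$-rational series in $D(s)$. Each of these numbers is rational or $-\infty$.

If there is a proper pro-isomorphic subgroup, iterating the corresponding
embedding gives infinitely many, so the abscissa is not $-\infty$. The
continuation now follows from Proposition~\ref{pro:continuation}.
\end{proof}

From now on let $\Gamma$ be virtually polycyclic, so that $F$ is finitely
generated. For \emph{every} prime $p$, the torsion subgroup of $F_p$ is the Sylow
$p$-subgroup $T_p$ of $T$, and $F_p/T_p$ is a compact open subgroup of
$\exp V_{\Q_p}$. The preimage $L_p$ of $\Pi$ in $G_p/T_p$ is the subgroup
$(F_p/T_p)\Delta$ of $\Delta_{\Q_p}$.

\begin{lemma}\label{lem:bad-primes}
If $\Gamma$ is virtually polycyclic, then every $\zeta_{\tau,p}(s)$ converges for
$\RE(s)>\alpha_0$.
\end{lemma}

\begin{proof}
Each $H\in\cH_{\tau,p}$ contains $T_p$, so it is determined by
$L(H)=(H/T_p)\cap L_p$. Fix $H_0\in\cH_{\tau,p}$. An isomorphism $H_0\to H$ over
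$Q$ induces an isomorphism $L(H_0)\to L(H)$ over $\Pi$. This extends to an
element $c\in\widetilde\aC(\Q_p)$, since $L(H_0)$ maps onto $\Pi$ and meets
$\exp V_{\Q_p}$ in a compact open subgroup. We have
$|G_p:H|=|G_p:H_0|\,|\det u(c)|_p^{-1}$.

The condition $c(L(H_0))\leq L_p$ confines $c$ to a compact subset of
$\aM(\Q_p)$. The stabiliser of $L(H_0)$ in $\widetilde\aC(\Q_p)$ is compact and
open. Translate on the left by representatives of the finitely many cosets of
$\aC(\Q_p)$. For real $s$, we find that $\zeta_{\tau,p}(s)$ is bounded by a
constant times
\[
\int_{\mathcal K\cap\aC(\Q_p)}|\det u|_p^s\,|\omega|_p
\]
for some compact $\mathcal K\subseteq\aM(\Q_p)$. The preimage of $\mathcal K$ in
$Y(\Q_p)$ is compact. There the integrand is locally monomial, with exponents
$b_is-a_i-1>-1$ when $s>\alpha_0$.
\end{proof}

\begin{proof}[Proof of the first part of Theorem~\ref{thm:polycyclic}]
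If $J$ were empty, then $\zeta^\wedge_\Gamma(s)=D(s)$ would converge everywhere,
by Lemma~\ref{lem:bad-primes}. But $\Gamma$ has infinitely many pro-isomorphic
subgroups. So $J\neq\varnothing$ and $\alpha_0<\alpha_1$. By the same lemma,
$D(s)$ is holomorphic for $\RE(s)>\alpha_0$, and it is positive at $\alpha_1$.

Thus $\zeta_\Gamma^\wedge(s)$ has abscissa $\alpha=\alpha_1$. It is holomorphic on
the line $\RE(s)=\alpha$, except for a pole of order $\beta$ at $s=\alpha$. The
asymptotic formula follows from Delange's Tauberian theorem, as
in~\cite[Section~4]{dSG}.
\end{proof}

\section{Subgroups isomorphic to the ambient group}\label{sec:iso}

It remains to prove the second part of Theorem~\ref{thm:polycyclic}. The upper
bound follows from $a_n^{\mathrm{iso}}(\Gamma)\leq a_n^\wedge(\Gamma)$. For the
lower bound we show that many pro-isomorphic subgroups contain a copy of
$\Gamma$ of bounded index.

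Choose $m_2\geq1$ with $F^{m_2}\cap T=1$, and let $S$ contain the primes dividing
$m_2$. For $p\notin S$ put $K_p=\aC(\Z_p)$. For $p\in S$, let $K_p$ be the compact
open subgroup of $\aC(\Q_p)$ whose elements stabilise $L_p$ and act trivially on
$L_p/(F_p/T_p)^{m_2}$. Let $\A$ and $\A_f$ denote the adeles and the finite
adeles of $\Q$. Put $K=\prod_pK_p$ and
\[
\cG^+=\{g\in\aC(\A_f)\mid g_p\in K_p\text{ for }p\in S,\quad
g_p(L_p)\leq L_p\text{ for }p\notin S\}.
\]
This is a monoid containing $K$.

For $g\in\cG^+$, let $H(g)\leq\Gamma$ be the preimage of the subgroup
$\{x\in\Delta\mid x\in g_p(L_p)\text{ for all }p\}$. It has index
$\|g\|=\prod_p|\det u(g_p)|_p^{-1}$, and it determines the coset $gK$. These
subgroups are counted by $\cZ(s)$. By Proposition~\ref{pro:continuation} and the
Tauberian theorem, the number of them of index at most $x$ is
$\asymp x^\alpha(\log x)^{\beta-1}$.

\begin{lemma}\label{lem:rational-point}
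If $\gamma\in\aC(\Q)\cap\cG^+$, then $H(\gamma)\cong\Gamma$.
\end{lemma}

\begin{proof}
The group $\Delta$ consists of the elements of $\Delta_\Q$ that lie in all the
$L_p$. So $\gamma$ maps $\Delta$ isomorphically onto $H(\gamma)/T$. By the choice
of $K_p$ for $p\in S$, it induces the identity on $\Gamma/F^{m_2}T$. The group
$\Gamma$ is the fibre product of $\Delta$ and $\Gamma/F^{m_2}$ over
$\Gamma/F^{m_2}T$. Hence $(\gamma,\mathrm{id})$ is an isomorphism from $\Gamma$
onto $H(\gamma)$.
\end{proof}

\begin{lemma}\label{lem:recurrence}
There is a constant $m$ such that, for every $g\in\cG^+$, there exists
$g'\in\cG^+$ with $\|g'\|\leq m$ and $gg'\in\aC(\Q)$.
\end{lemma}

\begin{proof}
We first find $g'$ without a bound. Let $\mathsf U$ be the unipotent radical of
$\aC$, and put $\mathsf H=\aC/\mathsf U$. Let $Z^+$ be the identity component of
the group of real points of the maximal $\Q$-split central torus of $\mathsf H$.
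The space $\mathsf H(\Q)Z^+\backslash\mathsf H(\A)$ carries a finite measure that
is invariant under right translations~\cite[Section~5]{Bo}.

Put $K'=K\cap gKg^{-1}$. The product of $\mathsf H(\R)$ and the image of $K'$
defines a non-empty open subset of this space. Poincar\'e recurrence, for right
translation by the image of $g$, yields $n\geq1$ and $k_1,k_2\in K'$ such that
$k_1g^nk_2^{-1}$ maps into $\mathsf H(\Q)$.

Now $\aC(\Q)$ maps onto $\mathsf H(\Q)$, and
$\mathsf U(\A_f)=\mathsf U(\Q)(\mathsf U(\A_f)\cap K)$ by strong approximation.
Hence $k_1g^nk\in\aC(\Q)$ for some $k\in K$. So we may take
$g'=(g^{-1}k_1g)\,g^{n-1}k\in\cG^+$.

By \cite[Theorem~5.1]{Bo}, the set $\aC(\Q)\backslash\aC(\A_f)/K$ is finite. Choose
representatives $g_j\in\cG^+$ for the double cosets that meet $\cG^+$, and
elements $g_j'$ for them as above. For $g=\gamma g_jk$ with $\gamma\in\aC(\Q)$ and
$k\in K$, take $g'=k^{-1}g_j'$. Then $m=\max_j\|g_j'\|$ is the required bound.
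\end{proof}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:polycyclic}]
By the two lemmata, each $H(g)$ contains, with index at most $m$, a subgroup
$H(\gamma)\cong\Gamma$, where $\gamma=gg'$.

Conversely, fix $\gamma$. Applying $\gamma^{-1}$ modulo $T$ turns the subgroups
$H(g)$ that contain $H(\gamma)$ with index at most $m$ into distinct subgroups of
$\Delta_\Q$ that contain $\Delta$ with index at most $m$. Such a subgroup is
determined by its intersection with $\exp V$. This intersection lies between
$F/T$ and the group generated by the $m!$th roots of elements of $F/T$, in which
$F/T$ has finite index. So the number of these subgroups is at most some
constant $m'$ that does not depend on $\gamma$. Therefore
\[
\sum_{n\leq mx}a_n^{\mathrm{iso}}(\Gamma)\;\geq\;
\frac1{m'}\,\#\{gK\subseteq\cG^+\mid\|g\|\leq x\}\;\asymp\;
x^\alpha(\log x)^{\beta-1}.\qedhere
\]
\end{proof}

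\end{document}
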